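# Stationary large deviations for the KMP model and a sharp universality theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carinci, Franceschini, Frassek, Giardinà and Redig proved a large deviation principle for the steady state of the open harmonic process, using an exact formula for that state. We remove the need for an exact formula. We prove the principle for the boundary-driven Kipnis–Marchioro–Presutti (KMP) model, with the rate function predicted by Bertini, Gabrielli and Lebowitz in 2005. This follows from a theorem on symmetric nearest-neighbour random averaging processes. We give a necessary and sufficient condition for their stationary laws to have the same large deviations as the Dirichlet distribution.

## 1. Introduction

### 1.1 The model and previous results

Fix $\alpha>0$ and $0<T_-<T_+$. The KMP model has energies $X_1,\dots,X_{N-1}\ge0$. At rate one, each neighbouring pair with total energy $S$ is replaced by $(US,(1-U)S)$, where $U\sim\mathrm{Beta}(\alpha,\alpha)$. In the particle version, $S$ is split binomially with parameter $U$. The original model [13] has $\alpha=1$. In the notation of [3], $\alpha=2s$.

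Let $Q_T$ be the law with shape $\alpha$ and mean $\alpha T$, Gamma for energies and negative binomial for particles. We allow both usual kinds of reservoir. At rate one, the left end site is either resampled from $Q_{T_-}$ or performs the above exchange with a fresh sample from $Q_{T_-}$. The right end site does the same with $T_+$. The *steady state* is the unique stationary law.

The logarithmic moment generating function $\psi(T,h)$ of $Q_T$ is finite for $h<h_c(T)$. Write $\psi^*(T,\rho)$ for its Legendre transform.

| | $\psi(T,h)$ | $h_c(T)$ | $\psi^*(T,\rho)$ |
|---|---|---|---|
| energies | $-\alpha\log(1-Th)$ | $1/T$ | $\frac\rho T-\alpha-\alpha\log\frac{\rho}{\alpha T}$ |
| particles | $-\alpha\log(1-T(e^h-1))$ | $\log(1+1/T)$ | $\rho\log\frac{\rho}{\alpha T}+(\alpha+\rho)\log\frac{\alpha(1+T)}{\alpha+\rho}$ |

Macroscopic fluctuation theory predicts that $\pi_N=N^{-1}\sum_iX_i\delta_{i/N}$ has, in the steady state, the rate function

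$$
I(\rho)=\inf_\tau\int_0^1\Big[\psi^*(\tau,\rho)-\alpha\log\frac{\tau'}{T_+-T_-}\Big]dx .\tag{1}
$$

The infimum is over $\tau\in C^1[0,1]$ with $\tau'>0$, $\tau(0)=T_-$ and $\tau(1)=T_+$. The best previous results are the following.

- Bertini, Gabrielli and Lebowitz [2] derived (1) for KMP from a dynamical large deviation principle. That principle is unproved, because $Q_T$ has only exponential tails.
- Carinci, Franceschini, Frassek, Giardinà and Redig [3] proved (1) for the integrable harmonic process. They showed that its steady state is a mixture of products $\bigotimes_i Q_{T_i}$ in which the normalized increments of $(T_i)$ are Dirichlet$(\alpha,\dots,\alpha)$. They explicitly leave KMP open. Redig and van Tol [14] extended the harmonic result to local observables.
- De Masi, Ferrari and Gabrielli [6], following a proposal in [1], showed that the KMP steady state is also a mixture over "hidden temperatures" $T_i$. They proved covariance bounds and a law of large numbers. Giardinà, Redig and van Tol [9] extended the representation to all $\alpha$. The mixing law is not Dirichlet, and no formula for it is known.
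- Heydecker [12] proved the dynamical lower bound at smooth paths on the torus and found pathological paths in dimension $d\ge2$. Giardinà and Sasamoto [10] study a different, large-spin limit.

The introduction of [12] describes the stationary large deviations of KMP as known, citing [2, 6]. As recalled above, the derivation in [2] is conditional, and [6] proves no large deviation principle. To my knowledge, (1) has not previously been proved for KMP.

### 1.2 New results

All large deviation principles (LDPs) have speed $N$, and spaces of measures carry the weak topology. For a probability measure $G\in\mathcal P[0,1]$ whose absolutely continuous part has density $m$, put

$$
H(G)=-\int_0^1\log m\,dx,\qquad \tau_G(x)=T_-+(T_+-T_-)\,G([0,x]).
$$

**Theorem A.** *For every $\alpha>0$, in the steady state of either version of the KMP model, $\pi_N$ satisfies the LDP on the finite positive measures on $[0,1]$. If $\pi=\rho\,dx+\pi^s$ with $\pi^s$ singular, the good rate function is*

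$$
I(\pi)=\min_{G\in\mathcal P[0,1]}\Big\{\alpha H(G)+\int\psi^*(\tau_G,\rho)\,dx+\int h_c(\tau_G)\,d\pi^s\Big\}.\tag{2}
$$

*When $\pi^s=0$, this equals (1). For continuous $h$ with $\max h<h_c(T_+)$, and with $\tau$ as in (1),*

$$
\lim_{N\to\infty}\frac1N\log\mathbb E\,e^{\sum_ih(i/N)X_i}=\sup_\tau\int_0^1\Big[\psi(\tau,h)+\alpha\log\frac{\tau'}{T_+-T_-}\Big]dx.\tag{3}
$$

*The same statements hold for the harmonic process with any $s=\alpha/2>0$.*

The additivity principles of [3] are consequences of (1) and (3), so they hold for KMP. The last term of (2) also corrects the 2023 arXiv version of [3], where singular measures are given infinite rate.

Theorem A rests on a more general result. Let

$$\Omega_N=\{0=\theta_0\le\theta_1\le\dots\le\theta_N=1\},\qquad g_e=\theta_e-\theta_{e-1}\quad(1\le e\le N).$$

For $a,b\ge0$ with $0<a+b\le1$, the jump $\theta\mapsto\theta^{e,a,b}$ raises $\theta_{e-1}$ by $ag_e$ and lowers $\theta_e$ by $bg_e$. Equivalently, gap $e$ gives a fraction $a$ of its mass to the left and a fraction $b$ to the right.

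Let $\Pi$ be a measure on such pairs, possibly of infinite total mass $|\Pi|$, invariant under $(a,b)\mapsto(b,a)$. Normalize time so that $\int a\,d\Pi=1$. Assume

$$
c:=\int a(1-a)\,d\Pi>0,\qquad v:=\tfrac12\int(a-b)^2d\Pi>0,\qquad\text{and set }\ \alpha:=c/v .
$$

Put $\Pi_e=\Pi$ on the *bulk* edges $2\le e\le N-1$. Let $\Pi_1$ and $\Pi_N$ be any measures, not depending on $N$, carried by $\{a=0\}$ and $\{b=0\}$ respectively, with $0<\int(a+b)\,d\Pi_e<\infty$. Define

$$
Lf(\theta)=\sum_{e=1}^N\int\big[f(\theta^{e,a,b})-f(\theta)\big]\,d\Pi_e .
$$

Let $\mu_N$ be a stationary law, meaning that $\int Lf\,d\mu_N=0$ for all Lipschitz $f$. One exists by compactness. Put $G_N=\sum_eg_e\delta_{e/N}$.

**Theorem B.** *Under $\mu_N$, the measures $G_N$ satisfy the LDP with rate function $\alpha H$ if and only if*

$$
|\Pi|=\infty\quad\text{or}\quad\Pi(\{(1,0)\})=0.\tag{$*$}
$$

Thus, under $(*)$, the large deviations depend on the dynamics only through $\alpha$. No reversibility or product structure is assumed. Gamma-type statistics for such mass transport models were predicted in [4, 5] from an additivity hypothesis.

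**Method.** We use only the stationarity equation, and no dynamical LDP. Section 2 proves a one-sided local equilibrium inequality for exponential tilts of $\mu_N$, in the spirit of the one-block estimate of [11]. Section 3 constructs a Lyapunov function for which this one inequality suffices. It uses inf-convolution, a standard device in the Hamilton–Jacobi approach to large deviations [8]. Section 4 obtains the lower bound by following the heat flow, as suggested by the computation in [2]. Sections 5 and 6 prove the necessity of $(*)$ and Theorem A.

Constants $C$ never depend on $N$ or $\theta$, and $N$ is taken large.

## 2. Local equilibrium under exponential tilts

Fix a compact set $\mathcal K\subset\mathbb R^2$. For each $N$, let $\Phi:\Omega_N\to\mathbb R$ and $Y=(Y_e)_{e=1}^N:\Omega_N\to\mathcal K^N$ satisfy:

- **(A1)** $|\Phi(\theta')-\Phi(\theta)|+\|Y(\theta')-Y(\theta)\|_2\le C\|\theta'-\theta\|_1$, where the norms are unnormalized.
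- **(A2)** $\sum_e|Y_{e+1}-Y_e|\le C$.
- **(A3)** Either $e^{-\Phi}Le^\Phi\le C/N$ everywhere, or $e^{-\Phi}Le^\Phi\ge -C/N$ everywhere.

Let $\nu_N$ be the probability measure proportional to $e^\Phi\mu_N$. Under $\mathbb E_N$, let $\theta\sim\nu_N$ and let $J$ be independent and uniform on $\{1,\dots,N\}$. Stationarity gives

$$
\mathbb E_N\big[e^{-\Phi}Le^\Phi\big]=0.\tag{4}
$$

Put $\xi^{(e)}=(Ng_{e+j})_{j\in\mathbb Z}$, with nonexistent gaps set to zero. Since $\mathbb E_N\xi^{(J)}_j\le1$, the pairs $(Y_J,\xi^{(J)})$ are tight in $\mathcal K\times[0,\infty)^{\mathbb Z}$.

**Lemma 1.** *For every limit point $(Y,\xi)$ and all bounded Borel functions $W\ge0$ and $m$ on $\mathcal K$,*

$$
\mathbb E\big[W(Y)\big(c\,\xi_0^2-2m(Y)\xi_0+m(Y)^2\big)\big]\ge0 .
$$

*The value $+\infty$ is allowed.*

*Proof.* Let $(V_{-1},V_0,V_1)=(a,-a-b,b)$ and $V_i=0$ otherwise. For local functions $f$, define

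$$\mathcal Lf(\xi)=\sum_j\int[f(\xi+\xi_jV_{\cdot-j})-f(\xi)]\,d\Pi .$$

*Step 1: local stationarity.* Let $f$ be bounded, local and Lipschitz, and let $\chi$ be Lipschitz on $\mathcal K$. Set

$$B=\frac1N\sum_e\chi(Y_e)f(\xi^{(e)}).$$

Here we omit a fixed number of indices at each end, so that only bulk jumps affect the $f(\xi^{(e)})$.

Write $\Delta$ for the change under a jump $(e',a,b)$. This jump has $\|\Delta\theta\|_1=(a+b)g_{e'}$. By (A1) and Cauchy–Schwarz, the change in the factors $\chi(Y_e)$ contributes at most $CN^{-1/2}(a+b)g_{e'}$ to $\Delta B$. Only boundedly many factors $f(\xi^{(e)})$ change. Since $\sum g_{e'}=1$, we obtain

$$
|\Delta B|\le CN^{-1/2},\qquad LB=\frac1N\sum_e\chi(Y_e)\mathcal Lf(\xi^{(e)})+O(N^{-1/2}).
$$

Stationarity applied to $e^\Phi B$ reads

$$
0=\mathbb E_N\Big[LB+B\,e^{-\Phi}Le^\Phi+\sum_{e'}\int(e^{\Delta\Phi}-1)\Delta B\,d\Pi_{e'}\Big].
$$

The last term is $O(N^{-1/2})$ by (A1). By (A3) and (4), $\mathbb E_N|e^{-\Phi}Le^\Phi|\le 2C/N$. Hence $\mathbb E_N[LB]\to0$.

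The function $\mathcal Lf$ is continuous. It is bounded in absolute value by a finite sum of terms $C\int\min(1,(a+b)\xi_j)\,d\Pi$, each of which is $o(\xi_j)$ as $\xi_j\to\infty$. So $\mathcal Lf(\xi^{(J)})$ is uniformly integrable, and $\mathbb E[\chi(Y)\mathcal Lf(\xi)]=0$.

By (A2), $\mathbb E[\chi(Y)f(\xi)]$ is unchanged when $\xi$ is shifted. Both identities extend to bounded Borel $\chi$.

*Step 2: second moments.* Take a bounded Borel $\chi\ge0$ with $\mathbb E\chi(Y)=1$, and write $\langle\cdot\rangle=\mathbb E[\chi(Y)\,\cdot\,]$. Suppose first that $\langle\xi_0^2\rangle<\infty$.

Apply Step 1 to $(\xi_0\wedge R)(\xi_n\wedge R)$. A jump at $j$ changes this function by at most $(a+b)\xi_j(\xi_0+\xi_n+\xi_j)$. Dominated convergence as $R\to\infty$ therefore gives $\langle\mathcal L(\xi_0\xi_n)\rangle=0$. With $C_n=\langle\xi_0\xi_n\rangle=C_{-n}$, this is the closed two-point equation (compare [5])

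$$
2(C_{n+1}-2C_n+C_{n-1})+\omega_nC_0=0,\qquad\omega_n=\int\sum_iV_iV_{i+n}\,d\Pi .
$$

Since $\int a^2d\Pi=1-c$, we have

$$\omega_2=\int ab\,d\Pi,\qquad\omega_0=4(1-c)+2\omega_2,\qquad\omega_1=-2(1-c)-2\omega_2,$$

and $\omega_n=0$ for $n\ge3$. Solving successively gives

$$C_1=(c-\omega_2/2)C_0,\qquad C_n=cC_0\quad(n\ge2).$$

Consequently

$$\langle\xi_0\rangle^2\le\lim_{n\to\infty}\Big\langle\Big(\frac1n\sum_{j=1}^n\xi_j\Big)^2\Big\rangle=c\langle\xi_0^2\rangle .$$

Thus $\langle c\xi_0^2-2m\xi_0+m^2\rangle\ge0$ for every constant $m$. This also holds when $\langle\xi_0^2\rangle=\infty$, since $\mathbb E\xi_0\le1$.

For a simple function $m$, take $\chi$ proportional to $W$ times the indicator of each level set of $m$, and sum. Uniform approximation gives the general case. ∎

## 3. The upper bound

Assume $(*)$ in Sections 3 and 4. It is used only through the next lemma.

**Lemma 2.** *For every $K>1$ there is $\lambda_0>0$ such that, whenever $0<\lambda\le\lambda_0$ and $0\le\lambda t\le\log K$,*

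$$
\int\big[(1-a+ae^{-t})^{-\lambda}+(1-a+ae^{t})^{-\lambda}-2\big]\,d\Pi\le0 .
$$

*Proof.* Put $u_-=-\log(1-a+ae^{-t})$ and $u_+=\log(1-a+ae^t)$. Both lie in $[0,t]$. The integrand is

$$e^{\lambda u_-}+e^{-\lambda u_+}-2\le\lambda(Ku_--u_+/K).$$

For $t\ge1$ we have $u_-/t\le\min(1,-\log(1-a))\le2a$. Dominated convergence gives $\int (u_-/t)\,d\Pi\to\Pi(\{(1,0)\})<\infty$ as $t\to\infty$. Fatou's lemma gives $\liminf\int (u_+/t)\,d\Pi\ge\Pi(a>0)\ge|\Pi|/2$. By $(*)$, the claim holds for $t\ge t_0$, where $t_0$ does not depend on $\lambda$.

For $t\le t_0$ we have

$$u_+-u_-=\log\big(1+4a(1-a)\sinh^2(t/2)\big)\ge a(1-a)t^2/C,\qquad u_-\le u_+\le Cat .$$

The integrand is at most $-\lambda(u_+-u_-)+K\lambda^2u_+^2$. Its integral is at most $(-c\lambda/C+C'\lambda^2)t^2$, which is nonpositive for small $\lambda$. ∎

### 3.1 The Lyapunov function

Fix $0<\beta<\alpha$, $M>1$ and $\delta>0$. Take $\lambda_0$ from Lemma 2 with $K=e^{2\beta M^2}$, and fix $\kappa$ with

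$$0<2\kappa<\min(\lambda_0,\alpha-\beta).$$

Constants in this section may depend on these parameters. On $(-\delta,\delta)$, define

$$
q(z)=1-(z/\delta)^4,\qquad d(z)=-\kappa\log q(z).
$$

The function $d$ is even and strictly convex, and $d'$ is a bijection onto $\mathbb R$. Concavity of $q$ gives

$$
(d')^2\le\kappa d''.\tag{5}
$$

On compact subintervals we have $d(z)\asymp z^4$, $|d'(z)|\le C|z|^3$ and $d''(z)\le Cz^2$. The Legendre transform $d^*$ is $C^1$, has derivative $(d')^{-1}$, and satisfies $0\le d^*(p)\le\delta|p|$.

For $w\in[1/M,M]^N$, put $p_i=\beta N(w_{i+1}-w_i)$ for $1\le i<N$, and $p_0=p_N=0$. Define

$$
\Psi(\theta,w)=\beta\sum_{e=1}^N(1+\log w_e-Nw_eg_e)-\sum_{i}d^*(p_i),\qquad\Phi(\theta)=\max_w\Psi(\theta,w).
$$

Without the constraint on $w$ and the penalty $d^*$, the maximum would be $-\beta\sum\log(Ng_e)$. Summation by parts gives

$$-\beta N\sum_e w_eg_e=\sum_i p_i\theta_i-\beta Nw_N.\tag{6}$$

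By strict concavity the maximizer is unique. From now on $w=w(\theta)$ denotes this maximizer, and

$$
z_i=(d')^{-1}(p_i),\qquad r_e=\frac1{Nw_e}\le\frac MN,\qquad\gamma_e=r_e+z_e-z_{e-1}.
$$

In particular $z_0=z_N=0$.

**Lemma 3.** *The following hold for every $\theta$.*

1. *$\gamma_e\ge0$, $\sum\gamma_e\le M$ and $\sum|z_e-z_{e-1}|\le2M$. If $z_{e-1}z_e>0$, then $\gamma_e=g_e$.*
2. *$d(z_i)\le\beta M^2$. Hence the $z_i$ lie in a fixed compact subinterval of $(-\delta,\delta)$, and $|p_i|\le C$.*
3. *$\Phi$ and $Y_e=(p_e,w_e)$ satisfy (A1) and (A2).*
4. *For every allowed jump,*
$$\Phi(\theta^{e,a,b})-\Phi(\theta)\le x_e:=d(z_{e-1}+a\gamma_e)+d(z_e-b\gamma_e)-d(z_{e-1})-d(z_e).$$

*Proof.* (1) Put $s_e=g_e-\gamma_e$. Differentiation gives $\partial\Psi/\partial w_e=-\beta Ns_e$.

If $s_e>0$, optimality forces $w_e=1/M$, so $z_{e-1}\le0\le z_e$ and $\gamma_e\ge0$. If $s_e<0$, it forces $w_e=M$, so $z_{e-1}\ge0\ge z_e$. Whenever $s_e\le0$ we have $\gamma_e\ge g_e\ge0$. Thus in all cases

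$$z_e-z_{e-1}\ge-M/N.$$

These increments sum to zero, which gives both bounds on sums.

(2) Suppose $z_i>0$, and put $n=\lceil Nz_i/M\rceil$. For $0\le j<n$ we have $z_{i+j}\ge z_i-jM/N>0$. Since $z_N=0$, this implies $i+n\le N$. Comparing with an upper Riemann sum for $\int_0^{z_i}d'$ gives

$$
\beta M\ge\beta(w_{i+n}-w_i)=\frac1N\sum_{j<n}d'(z_{i+j})\ge\frac{d(z_i)}M .
$$

If $z_i<0$, argue in the same way towards the left.

(3) By (6) and $|p_i|\le C$, we have $|\Phi(\theta')-\Phi(\theta)|\le C\|\theta'-\theta\|_1$. Write $\Delta$ for differences between values at $\theta'$ and $\theta$. Adding the two first-order optimality inequalities and summing by parts gives

$$
\beta M^{-2}\|\Delta w\|_2^2+\sum_i\Delta p_i\Delta z_i\le\sum_i\Delta p_i\Delta\theta_i .
$$

By (2), $\Delta p_i\Delta z_i\ge(\Delta p_i)^2/C$. Hence $\|\Delta p\|_2+\|\Delta w\|_2\le C\|\Delta\theta\|_2$, which proves (A1). Parts (1) and (2) give (A2).

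(4) Let $\sigma(s)=\max_{1/M\le u\le M}(-us)$. This function is subadditive and positively homogeneous. Take any $\theta'\in\Omega_N$, with gaps $g'$, and any $z'$ with $z'_0=z'_N=0$ and $|z_i'|<\delta$. Put $s'_e=g'_e-r_e-(z'_e-z'_{e-1})$. Every competitor $\tilde w$ satisfies

$$1+\log\tilde w_e\le\log w_e+N\tilde w_er_e,\qquad-d^*(\tilde p_i)\le d(z_i')-\tilde p_iz'_i .$$

Summing by parts and maximizing over $\tilde w$ gives

$$
\Phi(\theta')\le\beta\sum_e\log w_e+\sum_id(z'_i)+\beta N\sum_e\sigma(s'_e).
$$

By the optimality conditions in (1), equality holds for $(\theta',z')=(\theta,z)$.

Now take $\theta'=\theta^{e,a,b}$. Let $z'$ agree with $z$ except for

$$
\begin{aligned}
z'_{e-1}&=z_{e-1}+a\gamma_e=(1-a)z_{e-1}+a(z_e+r_e),\\
z'_e&=z_e-b\gamma_e=(1-b)z_e+b(z_{e-1}-r_e).
\end{aligned}
$$

By (2), these lie in a fixed compact subinterval of $(-\delta,\delta)$ for large $N$. The vector $s'$ is obtained from $s$ by moving $as_e$ to $e-1$ and $bs_e$ to $e+1$. So $\sum\sigma(s')\le\sum\sigma(s)$, and the claim follows. ∎

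### 3.2 Estimates on one edge

Define

$$
k(z)=d'(z)-\frac2\alpha\int_0^z d'(u)^2\,du,\qquad W(z)=d''(z)-\frac{d'(z)^2}\alpha .
$$

By (5),

$$
k(z)d'(z)\ge(1-2\kappa/\alpha)\,d'(z)^2,\qquad W\ge0,\qquad W(0)=0.\tag{7}
$$

Put

$$
E_e=\int(e^{x_e}-1)\,d\Pi_e,\qquad R_e=E_e+r_e\big(k(z_e)-k(z_{e-1})\big).
$$

**Lemma 4.** *For every edge, $E_e\le C/N^2$ and $R_e\le C/N^2$. For a bulk edge, with $m=1/w_e$ and $\zeta=N\gamma_e$,*

$$
N^2R_e=\frac{p_e^2m^2}{\alpha}-W(z_e)\big(c\zeta^2-2m\zeta+m^2\big)+O\Big(\frac{(1+\zeta)^3}N\Big).\tag{8}
$$

The first assertion holds even when a gap has macroscopic size. It takes the place of a superexponential tail estimate.

*Proof.* For a bulk edge, write $y=z_{e-1}$, $z=z_e$, $r=r_e$, $\gamma=r+z-y$ and $x=x_e$. Regard $E_e$ as a function $E(y,z,r)$. Put $S=(y^2+z^2)(z-y)^2$.

*The case $r=0$.* Let $Z$ equal $z$ with probability $a$ and $y$ otherwise. Then

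$$\mathbb EZ^4-(\mathbb EZ)^4\ge\operatorname{Var}(Z^2)+(\operatorname{Var}Z)^2\ge2a^2(1-a)^2S .$$

Therefore

$$q((1-a)y+az)\ge(1-a)q(y)+aq(z)+2\delta^{-4}a^2(1-a)^2S.\tag{9}$$

The arithmetic–geometric mean inequality and the symmetry of $\Pi$ give

$$
2E(y,z,0)\le\int\Big[\Big(\frac{q((1-a)y+az)}{q(y)}\Big)^{-2\kappa}+\Big(\frac{q((1-a)z+ay)}{q(z)}\Big)^{-2\kappa}-2\Big]d\Pi .
$$

Insert (9), noting that all values of $q$ involved lie in a fixed compact subset of $(0,1]$. Then apply Lemma 2 with $\lambda=2\kappa$ and $t=|\log(q(z)/q(y))|$. This is allowed because $\lambda t=2|d(z)-d(y)|\le2\beta M^2$. Since $\int a^2(1-a)^2d\Pi>0$, we obtain

$$E(y,z,0)\le-S/C .$$

*The case $r>0$.* Since $\int(a-b)\,d\Pi=0$,

$$
\partial_rE=\int\Big[a\big(e^xd'(y+a\gamma)-d'(z)\big)-b\big(e^xd'(z-b\gamma)-d'(z)\big)\Big]d\Pi .
$$

By the bounds on $d'$ and $d''$, this derivative is at most $C(y^2+z^2+r^2)(|z-y|+r)$ on $[0,r]$. The same bound holds for $|k(z)-k(y)|$. Young's inequality now gives

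$$
E(y,z,r)+r|k(z)-k(y)|\le-S/C+Cr(y^2+z^2+r^2)(|z-y|+r)\le C'r^2 .
$$

*Boundary edges.* For $e=1$ we have $a=0$ and $z_0=0$. Convexity gives $x_1\le b\,(d(r_1)-d(z_1))$. Hence

$$e^{x_1}-1\le(e^{bd(r_1)}-1)+(e^{-bd(z_1)}-1)\le b\,(Cr_1^4-z_1^4/C).$$

Since $|k(z_1)|\le C|z_1|^3$, Young's inequality gives $E_1+r_1|k(z_1)|\le Cr_1^4$. The edge $e=N$ is symmetric. This proves the first assertion.

*The expansion.* For a bulk edge, Taylor's formula gives, with errors $O((\gamma+r)^3)$,

$$
\begin{aligned}
\int x\,d\Pi&\simeq\gamma\big(d'(y)-d'(z)\big)+(1-c)\gamma^2d''(z)\simeq d''(z)(r\gamma-c\gamma^2),\\
\int(e^x-1-x)\,d\Pi&\simeq v\gamma^2d'(z)^2,\\
r\big(k(z)-k(y)\big)&\simeq r(\gamma-r)\big(d''(z)-2d'(z)^2/\alpha\big).
\end{aligned}
$$

Adding these and using $v=c/\alpha$ gives (8). ∎

### 3.3 The exponential moment

**Proposition 5.** $\limsup_N N^{-1}\log\int e^\Phi d\mu_N\le0$.

*Proof.* By Lemmas 3 and 4, $e^{-\Phi}Le^\Phi\le\sum_eE_e\le C/N$. So (A1)–(A3) hold. Moreover, (4) gives $\mathbb E_N\sum_eE_e\ge0$. Summing the other part of $R_e$ by parts, we get

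$$
\mathbb E_N[N^2R_J]\ge\mathbb E_N\Big[\frac1N\sum_{i=1}^{N-1}\frac{k(z_i)p_i}{\beta w_iw_{i+1}}\Big].\tag{10}
$$

By Lemma 3(1), $N\gamma_J$ is tight. Consider any subsequence along which $(p_J,w_J,N\gamma_J,\xi^{(J)})$ converges in law, to $(p,w,\zeta,\xi)$ say. Put $z=(d')^{-1}(p)$ and $m=1/w$.

By Lemma 3(1), either $N\gamma_J=\xi_0^{(J)}$, or $|z_J|\le|z_J-z_{J-1}|\le\gamma_J+r_J$. The last quantity tends to zero in probability. So $\zeta=\xi_0$ almost surely on $\{z\ne0\}$. Since $W(0)=0$, we may replace $\zeta$ by $\xi_0$ in the limit of (8).

We have $N^2R_J\le C$, and $J$ is a boundary edge with probability $2/N$. Fatou's lemma followed by Lemma 1 therefore gives

$$
\limsup\mathbb E_N[N^2R_J]\le\frac{\mathbb E[p^2m^2]}\alpha-\mathbb E\big[W(z)(c\xi_0^2-2m\xi_0+m^2)\big]\le\frac{\mathbb E[p^2m^2]}\alpha .
$$

By (7), the limit of the right side of (10) is at least

$$\frac{\alpha-2\kappa}{\beta}\cdot\frac{\mathbb E[p^2m^2]}{\alpha}.$$

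Since $\alpha-2\kappa>\beta$, it follows that $p=0$ almost surely. This holds for every limit point, so $\mathbb E_N\sum_i|p_i|=o(N)$.

Finally, $1+\log u\le u$ and $d^*\ge0$ give

$$\Phi\le\beta N(\max_e w_e-\min_e w_e)\le\sum_i|p_i| .$$

By Jensen's inequality, $\log\int e^\Phi d\mu_N=-\log\mathbb E_Ne^{-\Phi}\le\mathbb E_N\Phi\le o(N)$. ∎

Now let $w$ be any smooth positive function on $[0,1]$, and choose $M$ with $1/M\le w\le M$. Using $(w(e/N))_e$ as a competitor gives

$$
\Phi\ge\beta N\Big(1+\int\log w\,dx-\int w\,dG_N-\delta\int|w'|\,dx\Big)-C .
$$

Apply Proposition 5 and then let $\delta\downarrow0$. We obtain

$$
\limsup_N\frac1N\log\int e^{-\beta N\int w\,dG_N}d\mu_N\le-\beta\Big(1+\int\log w\,dx\Big).\tag{11}
$$

The function $H(G)$ is the relative entropy of Lebesgue measure with respect to $G$. The Donsker–Varadhan formula [7, Lemma 6.2.13] gives

$$H(G)=\sup_w\Big\{1+\int\log w\,dx-\int w\,dG\Big\},$$

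with the supremum over smooth positive $w$. In particular, $H$ is lower semicontinuous.

Chebyshev's inequality and (11) give the local upper bound with rate $\beta H$ at every $G$. Since $\mathcal P[0,1]$ is compact, the bound holds for all closed sets. Letting $\beta\uparrow\alpha$ proves the upper bound in Theorem B.

## 4. The lower bound

We first choose coordinates adapted to the boundary rates. Let $D_e=1$ in the bulk and $D_e=\int(a+b)\,d\Pi_e$ for $e\in\{1,N\}$. Set

$$y_i=\frac{\sum_{e\le i}D_e^{-1}}{\sum_{e\le N}D_e^{-1}}=\frac iN+O(1/N).$$

For smooth $p$ with $p(0)=p(1)=0$, put $p_i=p(y_i)$ and $\Phi_p=\sum_ip_i\theta_i$. Write $\mathbb E_N^p$ for the corresponding tilted expectation.

**Lemma 6.** *For every continuous $m$ on $[0,1]$,*

$$
\limsup_N\mathbb E^p_N\int\Big(\frac{2mp^2}\alpha-p'\Big)dG_N\le\frac1\alpha\int_0^1p^2m^2dx .
$$

*Proof.* Let $\varphi(u)=e^u-1-u\ge0$. By the choice of $y_i$, we have $ND_e(p_e-p_{e-1})=p'(e/N)+O(1/N)$ on every edge. Hence

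$$
e^{-\Phi_p}Le^{\Phi_p}=-\frac1N\int p'\,dG_N+O(N^{-2})+\sum_e\int\varphi\big((ap_{e-1}-bp_e)g_e\big)d\Pi_e .
$$

So (A1)–(A3) hold with $Y_e=e/N$. By (4),

$$
\mathbb E_N^p\int p'\,dG_N+O(1/N)\ge\mathbb E_N^p\Big[\mathbf 1_{\{1<J<N\}}N^2\int\varphi\big((ap_{J-1}-bp_J)g_J\big)d\Pi\Big].\tag{12}
$$

Put $\bar p_e=(p_{e-1}+p_e)/2$. Symmetry of $\Pi$ gives $\int(ap_{e-1}-bp_e)^2d\Pi\ge2v\bar p_e^{\,2}$. Also $\varphi(u)\ge u^2/C$ on bounded sets. The left side of (12) is bounded, so $\mathbf 1_{\{1<J<N\}}\bar p_JNg_J$ is bounded in $L^2$.

Choose a subsequence that attains the limsup and along which $(J/N,\xi^{(J)})$ converges in law to some $(Y,\xi)$. Then $Y$ is uniform on $[0,1]$. The $L^2$ bound and $p(0)=p(1)=0$ give

$$\mathbb E_N^p\int mp^2\,dG_N\to\mathbb E[m(Y)p(Y)^2\xi_0].$$

By Fatou's lemma and Lemma 1, the liminf of the right side of (12) is at least

$$
\frac c\alpha\,\mathbb E[p(Y)^2\xi_0^2]\ge\frac2\alpha\mathbb E[m(Y)p(Y)^2\xi_0]-\frac1\alpha\int p^2m^2dx .
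$$

Combining the last two displays with (12) proves the lemma. ∎

Let $P_t$ be the semigroup of $\partial_tm=m''$ on $[0,1]$ with Neumann boundary conditions. For every $G\in\mathcal P[0,1]$, the measure $P_\varepsilon G$ has a smooth positive density. Moreover,

$$P_\varepsilon G\to G\quad(\varepsilon\downarrow0),\qquad H(P_\varepsilon G)\le H(G),\tag{13}$$

where the inequality is Jensen's. It therefore suffices to prove the local lower bound at measures $G=m_0\,dx$ in the range of some $P_\varepsilon$.

Put $m_t=P_tm_0$, $w_t=1/m_t$ and $p_t=\alpha w_t'$. Then $p_t(0)=p_t(1)=0$, and direct differentiation gives

$$
-\alpha\,\partial_tw_t=\frac{2m_tp_t^2}\alpha-p_t',\qquad\frac1\alpha\int p_t^2m_t^2\,dx=\alpha\frac d{dt}\int\log m_t\,dx.\tag{14}
$$

Define

$$\ell_N(t)=\frac1N\log\int e^{\Phi_{p_t}}d\mu_N-\alpha w_t(1).$$

For smooth $u$, summation by parts gives $N^{-1}\sum_iu'(y_i)\theta_i=u(1)-\int u\,dG_N+O(1/N)$. Apply this to $w_t$ and $\partial_tw_t$. Uniformly for $t$ in compact sets,

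$$
\begin{aligned}
\ell_N(t)&=\frac1N\log\int e^{-\alpha N\int w_t\,dG_N}d\mu_N+O(1/N),\\
\ell_N'(t)&=-\alpha\,\mathbb E_N^{p_t}\int\partial_tw_t\,dG_N+O(1/N).
\end{aligned}
$$

The derivatives are uniformly bounded on compact time intervals. Lemma 6, (14) and Fatou's lemma give

$$\limsup_N\,[\ell_N(t)-\ell_N(0)]\le\alpha\int\log m_t\,dx+\alpha H(G).$$

Also $\ell_N(t)\ge-\alpha\max w_t-O(1/N)$, and $m_t\to1$ uniformly as $t\to\infty$. Therefore

$$
\liminf_N\frac1N\log\int e^{-\alpha N\int w_0\,dG_N}d\mu_N\ge-\alpha(1+H(G)).\tag{15}
$$

It remains to localize this bound. For $\tilde G=\tilde m\,dx+\tilde G^s$,

$$
\int w_0\,d\tilde G+H(\tilde G)-1-H(G)=\int\Big(\frac{\tilde m}{m_0}-1-\log\frac{\tilde m}{m_0}\Big)dx+\int w_0\,d\tilde G^s .
$$

This function of $\tilde G$ is nonnegative, lower semicontinuous, and zero only at $G$.

Let $\mathcal U$ be an open neighbourhood of $G$ on which $\int w_0\,d\tilde G\ge1-\varepsilon$. Apply Section 3 and Varadhan's upper bound on the compact set $\mathcal U^c$. The contribution of $\{G_N\notin\mathcal U\}$ to the integral in (15) has exponential rate strictly below $-\alpha(1+H(G))$. So (15) remains true with the integral restricted to $\{G_N\in\mathcal U\}$. Hence

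$$\liminf_N\frac1N\log\mu_N(G_N\in\mathcal U)\ge-\alpha H(G)-\alpha\varepsilon .$$

Every neighbourhood of $G$ contains such a set $\mathcal U$ for every $\varepsilon>0$. This proves the lower bound.

## 5. Necessity of $(*)$

Suppose $|\Pi|<\infty$ and $\varrho:=\Pi(\{(0,1)\})>0$. Put $A_2=\Omega_N$ and $A_n=\{g_3=\dots=g_n=0\}$ for $3\le n\le N-2$.

Boundary jumps do not change $g_3,\dots,g_{N-2}$. On functions of these variables, $L$ is a bounded jump operator, so the stationarity equation extends to indicators.

The set $A_n$ can be left only through jumps on edges $2$ and $n+1$. It is entered from $A_{n-1}\setminus A_n$ by the jump $(n,0,1)$. Hence

$$\varrho\,\big(\mu_N(A_{n-1})-\mu_N(A_n)\big)\le2|\Pi|\,\mu_N(A_n).$$

Iterating gives $\mu_N(A_{N-2})\ge(\varrho/(\varrho+2|\Pi|))^N$.

On $A_{N-2}$, the measure $G_N$ lies in the closed set $\{G:G((\frac13,\frac23))=0\}$, on which $H=\infty$. So the upper bound with rate $\alpha H$ fails. This completes the proof of Theorem B. ∎

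## 6. Proof of Theorem A

### 6.1 Hidden temperatures

Put $T_i=T_-+(T_+-T_-)\theta_i$. We check that each steady state has the form

$$\int\bigotimes_{i=1}^{N-1}Q_{T_i}\ \mu_N(d\theta)\tag{16}$$

for a measure $\Pi$ that satisfies $(*)$ and has $c/v=\alpha$.

For KMP, this representation is due to [6, 9]. We recall the argument. Let $\Gamma,\Gamma'$ be independent Gamma variables with shape $\alpha$ and scale one. Then

$$T\Gamma+T'\Gamma'=(\Gamma+\Gamma')\big((1-U')T+U'T'\big),$$

where $U'\sim\mathrm{Beta}(\alpha,\alpha)$ is independent of $\Gamma+\Gamma'$. Splitting $\Gamma+\Gamma'$ by a fresh Beta variable produces two independent Gamma variables again.

So an exchange maps $Q_T\otimes Q_{T'}$ to the average of $Q_{T''}\otimes Q_{T''}$, where $T''=(1-U')T+U'T'$. The particle case follows by replacing each energy with a Poisson variable of that mean. Up to a common time factor, the temperatures therefore evolve with

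$$\Pi=2\,\mathrm{Law}(U',1-U'),\qquad c=\frac{\alpha}{2\alpha+1},\qquad v=\frac1{2\alpha+1}.$$

The two kinds of reservoir give $\Pi_1=2\delta_{(0,1)}$ or $\Pi_1=2\,\mathrm{Law}(0,U')$, and symmetrically for $\Pi_N$. Hence (16) is stationary, so it is the steady state. Condition $(*)$ holds because $U'$ has no atoms.

For the harmonic process, [3] gives (16) with Dirichlet$(\alpha,\dots,\alpha)$ gaps. As in [9], let each gap send a fraction $u$ to each neighbour separately, at rate $\alpha u^{-1}(1-u)^{\alpha-1}du$. The Dirichlet law is reversible for this dynamics. Indeed, the flux density of $(g,g')\to(g-y,g'+y)$ is proportional to $(g-y)^{\alpha-1}(g')^{\alpha-1}/y$, and so is that of the reverse move. Here $(*)$ holds, $c=\alpha/(\alpha+1)$ and $v=1/(\alpha+1)$.

### 6.2 The joint LDP

Let $\mathcal I(G,\pi)$ be the expression in braces in (2). We prove that $(G_N,\pi_N)$ satisfies the LDP with rate $\mathcal I$.

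For $0<h<h_c(T_+)$ we have $\mathbb Ee^{h\sum X_i}\le e^{N\psi(T_+,h)}$. This gives exponential tightness. By [7, Theorem 4.1.11 and Lemma 1.2.18], it suffices to prove matching local bounds. We use two facts: the map $G\mapsto\tau_G$ is continuous into $L^1$, and $\tau_{G_N}=T_i$ on $[i/N,(i+1)/N)$.

*Local upper bound.* Fix $(G,\pi)$, and let $h$ be continuous with $h<h_c(\tau_G)$ on $[0,1]$. The map $(\tilde G,x)\mapsto h_c(\tau_{\tilde G}(x))$ is lower semicontinuous. So this inequality holds with a uniform margin for $\tilde G$ near $G$.

Conditioning on $\theta$ and using Chebyshev's inequality and Theorem B, we get the local upper bound with rate $\alpha H(G)+F(h)$, where

$$F(h)=\int h\,d\pi-\int\psi(\tau_G,h)\,dx .$$

It remains to optimize over $h$. Let $h$ be bounded and Borel, with $h\le h_c(\tau_G)-\varepsilon$. Choose uniformly bounded continuous $h_j$ converging to $h$ almost everywhere for $\pi+dx$. Choose continuous $f_j\uparrow h_c(\tau_G)$. Then $\min(h_j,f_j-\varepsilon)$ is an admissible continuous function, and its $F$-value tends to $F(h)$. So such Borel functions may also be used.

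Take $h=h_c(\tau_G)-\varepsilon$ on a Lebesgue-null set carrying $\pi^s$. Elsewhere, let $h$ maximize $h\rho-\psi(\tau_G,h)$ over $[-1/\varepsilon,h_c(\tau_G)-\varepsilon]$. As $\varepsilon\downarrow0$, monotone convergence gives the rate $\mathcal I(G,\pi)$.

*Local lower bound.* First let $\pi=\rho\,dx$ with $\rho$ continuous and positive. Under $\bigotimes_iQ_{\rho(i/N)/\alpha}$, we have $\pi_N\to\pi$ in probability. The entropy of this law relative to $\bigotimes_iQ_{T_i}$ is

$$\sum_i\psi^*(T_i,\rho(i/N))=N\int\psi^*(\tau_{G_N},\rho)\,dx+o(N),$$

uniformly in $\theta$. The entropy inequality and Theorem B give the local lower bound with rate $\mathcal I(G,\pi)$.

It now suffices to approximate any pair of finite rate by such pairs, without increasing $\mathcal I$ in the limit. We use the bounds

$$|\partial_T\psi^*(T,\rho)|\le C(1+\rho),\qquad\partial_\rho\psi^*(T,\rho)\le h_c(T).\tag{17}$$

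1. Move any atom of $G$ at $1$ to $1-\varepsilon$. This preserves $H$ and does not increase the singular term in (2). By (17), it changes the middle term by $o(1)$. So we may assume that $\tau_G$ is continuous at $1$.
2. Spread the mass of $\pi^s$ at each $x$ uniformly over $[x_\varepsilon,x_\varepsilon+\varepsilon]$, where $x_\varepsilon=\min(x,1-\varepsilon)$. Since $h_c(\tau_G)$ is nonincreasing, (17) shows that this adds at most $\int h_c(\tau_G(x_\varepsilon))\,\pi^s(dx)$ to the middle term. This quantity tends to the singular term that was removed. So we may assume $\pi^s=0$.
3. Replace $\rho$ by $\max(\rho,\varepsilon)$. For $\varepsilon<\alpha T_-$ this does not increase $\psi^*$. Then approximate in $L^1$ by continuous functions bounded below by $\varepsilon$, using that $\psi^*(T,\cdot)$ is uniformly Lipschitz on $[\varepsilon,\infty)$.

This proves the joint LDP. The contraction principle gives (2).

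When $\pi^s=0$, (13), (17) and dominated convergence allow us to restrict (2) to measures $G$ with continuous positive density. For these,

$$H(G)=-\int_0^1\log\frac{\tau_G'}{T_+-T_-}\,dx,$$

so (2) equals (1).

Finally, for $h$ as in (3),

$$\mathbb E\big[e^{\sum_i h(i/N)X_i}\,\big|\,\theta\big]=\exp\Big(N\int\psi(\tau_{G_N},h)\,dx+o(N)\Big),$$

uniformly in $\theta$. The integral is a bounded continuous function of $G_N$. Theorem B, Varadhan's lemma and (13) give (3). ∎

## References

1. L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, *Stochastic interacting particle systems out of equilibrium*, J. Stat. Mech. (2007); arXiv:0705.1247.
2. L. Bertini, D. Gabrielli, J. L. Lebowitz, *Large deviations for a stochastic model of heat flow*, J. Stat. Phys. 121 (2005), 843–885.
3. G. Carinci, C. Franceschini, R. Frassek, C. Giardinà, F. Redig, *Large deviations and additivity principle for the open harmonic process*, Commun. Math. Phys. 406 (2025), 103; arXiv:2307.14975.
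4. S. Chatterjee, P. Pradhan, P. K. Mohanty, *Gammalike mass distributions and mass fluctuations in conserved-mass transport processes*, arXiv:1306.5591.
5. A. Das, S. Chatterjee, P. Pradhan, *Spatial correlations, additivity and fluctuations in conserved-mass transport processes*, arXiv:1602.03345.
6. A. De Masi, P. A. Ferrari, D. Gabrielli, *Hidden temperature in the KMP model*, J. Stat. Phys. 191 (2024); arXiv:2310.01672.
7. A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
8. J. Feng, T. G. Kurtz, *Large Deviations for Stochastic Processes*, AMS, 2006.
9. C. Giardinà, F. Redig, B. van Tol, *Intertwining and propagation of mixtures for generalized KMP models and harmonic models*, arXiv:2406.01160.
10. C. Giardinà, T. Sasamoto, *Large spin large deviations for interacting particle systems*, arXiv:2610.33523.
11. M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions*, Commun. Math. Phys. 118 (1988), 31–59.
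12. D. Heydecker, *Pathological large deviations of the KMP process in dimension $d\ge2$*, arXiv:2605.26652.
13. C. Kipnis, C. Marchioro, E. Presutti, *Heat flow in an exactly solvable model*, J. Stat. Phys. 27 (1982), 65–74.
14. F. Redig, B. van Tol, *Ergodic properties of the harmonic process*, arXiv:2604.17469.
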